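# Complete intersections and linear sections are recognized by their minimal rational tangents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Fano manifold of Picard number one is a weighted complete intersection if its variety of minimal rational tangents (VMRT) is a smooth nondegenerate complete intersection of positive dimension. We deduce the conjecture of Ionescu and Russo that a projective manifold is a complete intersection when its variety of lines through a general point is one. We prove the same kind of theorem for sections of small codimension of Hermitian symmetric spaces. No isotriviality is assumed. These results come from a general theorem which determines, from the VMRT at a single point, a flat degeneration of the section ring of the manifold.

## 1. Introduction

We work over ℂ. Let $X$ be a projective manifold of dimension $n$. Let $\mathcal K$ be a *family of minimal rational curves*, that is, a component of the space of rational curves whose members through a general point $x$ form a nonempty projective family. Their tangent directions at $x$ form the VMRT
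$$Z\subset \mathbb PU,\qquad U=T_xX.$$
We write $\hat Z\subset U$ for its affine cone. If $X$ has Picard number one, then it is Fano. In that case $L$ denotes the ample generator of $\operatorname{Pic}X$, and $R(X)=\bigoplus_m H^0(X,L^m)$.

The recognition problem of Hwang and Mok asks how far $Z$ determines $X$ when the Picard number is one. For arbitrary Picard number, one asks for the germs of minimal rational curves with given $Z$ (see [Hw26] and [Liu, Question 1.1(2)]).

### Previous results

**Quasi-homogeneous models.** Recognition is known for homogeneous spaces associated with a long root [Mok, HH], for symplectic and odd symplectic Grassmannians [HL21], and for further horospherical varieties [HoK]. Hwang and Li [HL24] classified the germs when $Z$ is an adjoint variety, outside type $A_{\ge3}$. Liu [Liu] determined all flag varieties $Z$ to which their criterion applies, and all flag varieties with injective Gaussian map. The criterion fails for $Fl(1,l-1;l)$ and $Gr_\omega(2,2l)$ with $l\ge4$, although their Gaussian maps are injective. These works use the differential geometry of $G$-structures. They require isotriviality, meaning that the projective type of $Z$ is independent of $x$.

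**Complete intersections.** Hwang [Hw13] proved that if $X$ has Picard number one and $Z$ is a smooth hypersurface, then $X$ is a quadric. Fu and Hwang [FH18] proved that isotriviality implies local flatness for many complete intersections $Z$. C. Li [Li] proved, under an additional hypothesis, that in Picard number one only quadrics have a locally flat structure of this type. If $Z$ has codimension at most three and the curves are assumed to have degree one, the classifications of Fujita and Mukai apply.

**Embedded manifolds.** Ionescu and Russo conjectured Theorem 1.2 below [IR, Conjecture 3.7]. They proved it for manifolds of small codimension cut out by quadrics. They also showed that it follows from Hartshorne's conjecture when $\dim Z\ge (n-1)/2$.

### New results

**Theorem 1.1.** *Let $X$ have Picard number one. Suppose that its VMRT at a general point is a smooth complete intersection of positive dimension and multidegree $(d_1,\dots,d_c)$, with $c\geq1$ and all $d_i\ge2$. Then the members of $\mathcal K$ have $L$-degree one, and*
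$$R(X)\cong \mathbb C[x_0,\dots,x_n,y_1,\dots,y_c]/(F_1,\dots,F_c),$$
*where $\deg x_j=1$, $\deg y_i=d_i-1$ and $\deg F_i=d_i$. Thus $X$ is a weighted complete intersection. Moreover:*

*(a) If all $d_i=2$, then $X$ is a complete intersection of $c$ quadrics.*

*(b) If the multidegree is $(2,3,\dots,d)$ with $d$ prime, then $X$ is a hypersurface of degree $d$ in $\mathbb P^{n+1}$.*

*(c) If $c=1$, or if the VMRT-structure is locally flat, then $X$ is a quadric.*

Weights are necessary: double covers of $\mathbb P^n$ also have complete intersection VMRTs [HK]. Part (c) recovers Hwang's theorem and removes the additional hypothesis from [Li].

**Theorem 1.2 (the Ionescu–Russo conjecture).** *Let $X\subset\mathbb P^N$ be a projective manifold covered by lines. Suppose that the variety of lines through a general point $x$ is a smooth irreducible nondegenerate complete intersection in $\mathbb PT_xX$. Then $X\subset\mathbb P^N$ is a complete intersection.*

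Next let $S$ be one of the following Hermitian symmetric spaces. Let $W\subset\mathbb PV$ be its VMRT, and put $r=\dim S=\dim V$.

| $S$ | $W$ | $\delta$ |
|---|---|---|
| $\mathbb P^r$ | $\mathbb P^{r-1}$ | $r-1$ |
| $LG(l,2l)$, $l\ge3$ | $v_2(\mathbb P^{l-1})$ | 1 |
| $Gr(a,a+b)$, $2\le a\le b$, $b\ge3$ | $\mathbb P^{a-1}\times\mathbb P^{b-1}$ | 2 |
| spinor variety $\mathbb S_l$, $l\ge5$ | $Gr(2,l)$ | 4 |
| $E_6/P_1$ | $\mathbb S_5$ | 6 |
| $E_7/P_7$ | $E_6/P_1$ | 8 |

By a *line* in $\operatorname{Proj}A$ we mean a smooth rational curve of degree one for the grading. The germ of an immersed curve is taken along its normalization.

**Theorem 1.3.** *Let $0\le c<\delta$. Let $f_1,\dots,f_c$ be forms on $V$ of degrees $d_i\ge1$ such that the scheme $Z=W\cap\{f_1=\dots=f_c=0\}$ is smooth of codimension $c$ in $W$. Let $U\subset V$ be cut out by those $f_i$ that are linear. Suppose that the VMRT of $X$ at a general point is projectively equivalent to $Z\subsetneq\mathbb PU$. Then there is a graded algebra*
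$$A=R(S)[\,y_i: d_i\ge2\,]/(F_1,\dots,F_c),\qquad \deg y_i=d_i-1,\quad \deg F_i=d_i,$$
*with $F_1,\dots,F_c$ a regular sequence, such that:*

1. *the germ of a general member of $\mathcal K$ is biholomorphic to the germ of a line in the smooth locus of $\operatorname{Proj}A$;*
2. *if $X$ has Picard number one, then $R(X)\cong A$.*

In particular, if $Z$ is a linear section of $W$ of codimension $c<\delta$ and $X$ has Picard number one, then $X$ is a linear section of $S$. The case $c=0$ is Mok's theorem.

**Corollary 1.4.**

1. *Let $(Z,S)$ be one of*
$$(Fl(1,l-1;l),\,Gr(l,2l)),\qquad (Gr_\omega(2,2l),\,\mathbb S_{2l}),\qquad (F_4/P_4,\,E_7/P_7),$$
*with $l\ge3$. If $X$ has VMRT $Z$, then a general member of $\mathcal K$ has the germ of a line in a possibly singular hyperplane section of $S$. The manifolds of Picard number one with VMRT $Z$ are exactly the smooth hyperplane sections of $S$.*
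2. *Of the six non-homogeneous smooth projective symmetric varieties of Picard number one [Ru], exactly four are determined by their VMRT among manifolds of Picard number one. They are the hyperplane sections of $Gr(3,6)$, $\mathbb S_6$ and $E_7/P_7$, and the double Cayley Grassmannian.*

Together with [Mok, HL24], part 1 describes the germs for every flag variety with injective Gaussian map, as listed in [Liu, Theorem A].

### The general theorem

Let $I^{(k)}\subset\mathbb C[U]$ be the ideal of polynomials vanishing to order at least $k$ along $\hat Z$, with $I^{(k)}=\mathbb C[U]$ for $k\le0$. Define
$$B(Z)=\bigoplus_{k\in\mathbb Z}I^{(k)}t^{-k}\subset\mathbb C[U][t,t^{-1}].$$
We grade this algebra by total degree, with $\deg t=1$. It has a second grading, by the degree in $U$ alone, which we call *weight*. Consider the condition
$$H^1(\mathbb PU,\mathcal I_Z^k(d))=0\quad\text{for all }k\ge1\text{ and }d\in\mathbb Z.\tag{$*$}$$

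**Theorem 1.5.** *Suppose that the VMRT $Z\subsetneq\mathbb PU$ at a general point $x$ is smooth, irreducible, nondegenerate and of positive dimension, and that it satisfies $(*)$. Then there is a graded domain $A$, with a multiplicative decreasing filtration that is finite in each degree, with the following properties.*

1. *$\operatorname{gr}A\cong B(Z)$ as bigraded algebras.*
2. *If $B(Z)$ is finitely generated, then each member of $\mathcal K$ through $x$ has the germ of a line in the smooth locus of $\operatorname{Proj}A$. So do its small deformations.*
3. *If $X$ has Picard number one, then the members of $\mathcal K$ have $L$-degree one, and $A=R(X)$, filtered by the order of vanishing at $x$.*

Condition $(*)$ is a higher-order form of the injectivity of the Gaussian map (Remark 2.2). Some such condition is needed, since §6.3 exhibits manifolds with the same VMRT and different $h^0(L)$. We do not treat singular VMRTs, or cone structures that do not come from rational curves.

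The proof constructs sections on a neighborhood of the whole cone swept out by the curves through $x$, including its vertex. The normal bundle of this cone depends only on $Z$, and $(*)$ kills every obstruction to extending sections from it.

Several classical ideas enter. The growth estimate for formal sections follows Hartshorne [Ha]. The argument excluding ramification follows Hwang and Mok [HM01]. Reading depths of symbolic powers from an associated graded ring is familiar for determinantal ideals [BV]. The algebra $B(Z)$ is closely related to the symbol systems of [FH20].

## 2. The algebra $B(Z)$

Let $Z\subsetneq\mathbb PU$ be smooth of dimension $p\ge1$, with normal bundle $N_Z$, and let $n=\dim U$. Put $B=B(Z)$ and $G_k=I^{(k)}/I^{(k+1)}$. Then $B/tB=\bigoplus_{k\ge0}G_k$. Setting $t=1$ identifies the degree $m$ part of $B$ with
$$B_m=\bigoplus_{d\ge0} I^{(d-m)}_d\subset\mathbb C[U].$$
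The depth of a graded module is always taken at the irrelevant ideal. We write $H^i_*$ for the direct sum of $H^i$ over all twists.

**Lemma 2.1.**

*(a) $B_m$ consists of the polynomials having degree at most $m$ on every line $u+\mathbb Cz$, where $u\in U$ and $z\in\hat Z$.*

*(b) If $Z$ is nondegenerate, then $\dim B_m\le(m+1)^n$.*

*(c) Condition $(*)$ holds if and only if $\operatorname{depth}G_k\ge2$ for all $k\ge0$.*

*Proof.* (a) Both spaces are stable under dilations, so it suffices to consider a form $g$ of degree $d$. We have $g(u+sz)=s^dg(z+u/s)$. This has degree at most $m$ in $s$ for all $u$ exactly when $g$ vanishes to order at least $d-m$ at $z$.

(b) Choose a basis of $U$ inside $\hat Z$. By (a), elements of $B_m$ have degree at most $m$ in each coordinate.

(c) There is an exact sequence
$$0\to G_k\to H^0_*(\operatorname{Sym}^kN_Z^*)\to H^1_*(\mathcal I_Z^{k+1})\to H^1_*(\mathcal I_Z^k).$$
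So $\operatorname{depth}G_k\ge2$ exactly when the last map is injective. Since $n\ge3$, we have $H^1_*(\mathcal O_{\mathbb PU})=0$. The claim follows by induction on $k$. ∎

**Remark 2.2.** Let $Z$ be nondegenerate and satisfy $(*)$. The kernel of the Gaussian map consists of the skew forms $\omega$ with $\omega(z,T_z\hat Z)=0$ for all nonzero $z\in\hat Z$. Such a form defines a section $z\mapsto\omega(z,\cdot)$ of $N_Z^*(2)$. By $(*)$, this section is the differential of a quadric. Hence $\omega$ is also symmetric, so it is zero. (Compare [FH18, §5].)

**Lemma 2.3.** *Let $X$ have Picard number one and contain $U$ as a Zariski open subset. Suppose that the general members of $\mathcal K$ are the closures of the general lines $u+\mathbb Cz$, $z\in\hat Z$. Then $R(X)=B(Z)$.*

*Proof.* The complement $D=X\setminus U$ is a prime divisor generating $\operatorname{Pic}X$. Thus $H^0(X,L^m)$ consists of the polynomials with a pole of order at most $m$ along $D$. A general member of $\mathcal K$ avoids any given subset of codimension two [Ko, II.3.7]. It meets $D$ transversally, by generic smoothness. So the pole order of a polynomial equals its degree on a general line $u+\mathbb Cz$. Now apply Lemma 2.1(a). ∎

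The hypotheses of Lemma 2.3 hold for irreducible Hermitian symmetric spaces. More generally, they hold when $X$ has Picard number one, $Z$ is smooth, irreducible and nondegenerate, and the VMRT-structure is locally flat. See [FH12, Proposition 6.13] and [FH20, Proposition 5.4].

## 3. The cone of minimal rational curves

In §§3–4 we assume the hypotheses of Theorem 1.5.

We use the following standard facts [Ko, II.3], [Ke], [HM04]. For general $x$, the space $\mathcal K_x$ of members with a marked point mapping to $x$ is smooth and projective. These curves are free, are immersed at the marked point, and have anticanonical degree $\dim\mathcal K_x+2$. The tangent map $\mathcal K_x\to Z$ is finite and birational.

Since $Z$ is smooth, the tangent map is an isomorphism. The universal family is therefore a $\mathbb P^1$-bundle $\pi:P\to Z$, with a section $E$ and a morphism $\mu:P\to X$ contracting $E$ to $x$. The differential of $\mu$ identifies $N_{E/P}$ with $\mathcal O_Z(-1)\subset U\otimes\mathcal O_Z$.

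Let $\Gamma=\operatorname{Proj}G_0[t]$ be the projective cone over $Z$, with vertex $v$. It is normal, because $\operatorname{depth}G_0\ge2$.

**Lemma 3.1.** *The variety $P$ is the blow-up of $\Gamma$ at $v$, and $\mu$ descends to a morphism $\nu:\Gamma\to X$ that is locally a closed embedding in the analytic topology. There is a quotient bundle*
$$\mu^*T_X\to Q\cong\pi^*(N_Z(-1))$$
*which is the normal bundle of $\nu$ over $P\setminus E=\Gamma\setminus\{v\}$.*

*Proof.* Pull back by $\mu$ an effective ample divisor not containing $x$. The result is finite and flat over $Z$, and it lies in the bundle of affine lines $P\setminus E$. Its fibrewise barycentre is a section disjoint from $E$. Hence $P$ is the projective completion of $N_{E/P}=\mathcal O_Z(-1)$, which is the blow-up of $\Gamma$ at $v$.

By normality, $\mu$ descends to $\nu$. The linear map $d\nu_v:T_v\Gamma=U\to U$ is the identity on $\hat Z$, so it is the identity. Thus $\nu$ is a closed embedding near $v$.

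Put $\mathcal T=T_P(-\log E)\otimes\mathcal O_P(E)$. Near a point of $E$, choose coordinates $(s,z)$ with $E=\{s=0\}$. Then $\mu=s\,u(z)+O(s^2)$, where $u(z)\in\hat Z$ represents $z$. The bundle $\mathcal T$ has the basis $\partial_s,\ s^{-1}\partial_{z_i}$. So $d\mu$ defines a map $\mathcal T\to\mu^*T_X$, and along $E$ this basis maps to $u(z),\ \partial u/\partial z_i$. The map is therefore injective along $E$, with cokernel $N_Z(-1)$ there.

On a fibre of $\pi$, both $\mathcal T$ and $\mu^*T_X$ have degree $p+2$. So the cokernel of the restricted map has degree zero. Its torsion-free quotient is a quotient of a nef bundle and has nonnegative degree. The cokernel is therefore torsion-free and nef of degree zero, hence trivial.

Thus $Q=\mu^*T_X/\mathcal T$ is a vector bundle that is trivial on the fibres of $\pi$. It follows that $Q\cong\pi^*(Q|_E)=\pi^*(N_Z(-1))$, and that $\mu$ is an immersion off $E$. ∎

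Since $\nu$ is locally a closed embedding, small open subsets of $X$ glue along $\Gamma$ to a complex manifold $M\supset\Gamma$. The map $\nu$ extends to a local biholomorphism $\nu:M\to X$. The germ of $M$ along $\Gamma$ is the ringed space $(\Gamma,\nu^{-1}\mathcal O_X^{an})$. We shrink $M$ freely and keep it connected.

Fix an ample line bundle $H$ on $X$, taking $H=L$ if the Picard number is one. Let $e$ be its degree on $\mathcal K$.

**Lemma 3.2.** *There is a line bundle $\mathcal L$ on $M$ with $\mathcal L|_\Gamma\cong\mathcal O_\Gamma(1)$ and $\mathcal L^e\cong\nu^*H$.*

*Proof.* The pullbacks of $H$ and of $\mathcal O_\Gamma(e)$ to $P$ are both trivial on $E$ and have degree $e$ on the fibres. So they are isomorphic, and $\nu^*H|_\Gamma\cong\mathcal O_\Gamma(e)$.

Choose local generators $\ell_i$ of $\mathcal O_\Gamma(1)$, and lift the $\ell_i^e$ to local generators of $\nu^*H$. Near $\Gamma$, each transition function has a unique $e$-th root restricting to $\ell_i/\ell_j$. By uniqueness, these roots form a cocycle. ∎

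Let $\mathcal J^{(k)}\subset\mathcal O_M$ be the ideal of functions vanishing to order at least $k$ along $\Gamma$. Put $\mathcal G_k=\mathcal J^{(k)}/\mathcal J^{(k+1)}$.

**Lemma 3.3.** *The sheaf $\mathcal G_k$ is a torsion-free coherent $\mathcal O_\Gamma$-module. For every $m$,*
$$H^0(\Gamma,\mathcal G_k(m))\cong\bigoplus_{d\le k+m}(G_k)_d,\qquad H^1(\Gamma,\mathcal G_k(m))=0.$$

*Proof.* Extend the linear coordinates on $\hat Z=\{t\ne0\}\subset\Gamma$ to holomorphic functions on $M$ near $v$. They form a coordinate system, since $T_v\Gamma=T_vM$. In these coordinates $\Gamma$ is exactly the cone $\hat Z$.

A power series vanishes to order $k$ along a cone if and only if its homogeneous components do. So $\mathcal J^{(k)}=I^{(k)}\mathcal O_M$ near $v$. In particular, $\mathcal G_k$ is coherent, and it has depth at least two at $v$ by Lemma 2.1(c).

Away from $v$, Lemma 3.1 gives
$$\mathcal G_k=\operatorname{Sym}^kQ^*\cong\pi^*\big((\operatorname{Sym}^kN_Z^*)(k)\big).$$
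The sheaf associated with the graded module $G_k[t](k)$ has the same description away from $v$, and it also has depth at least two at $v$. A coherent analytic sheaf of depth at least two at $v$ is the direct image of its restriction to the complement of $v$. Hence the two sheaves are isomorphic, and they are torsion-free.

Finally, $\operatorname{depth}G_k[t]\ge3$. By GAGA and the comparison with local cohomology, $H^1$ vanishes and $H^0=(G_k[t])_{k+m}$. ∎

## 4. Proof of Theorem 1.5

Let $A_m$ be the space of germs along $\Gamma$ of holomorphic sections of $\mathcal L^m$, and let $A=\bigoplus_{m\ge0}A_m$. This is a domain. We filter it by the order of vanishing at $v$.

### Step 1. Formal sections

Put
$$\hat A_m=\varprojlim_k H^0\big(\Gamma,\mathcal L^m/\mathcal J^{(k)}\mathcal L^m\big).$$
By Lemma 3.3, all transition maps are surjective, with kernels $H^0(\Gamma,\mathcal G_k(m))$. Therefore
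$$\dim\hat A_m=\sum_{k\ge0}\ \sum_{d\le k+m}\dim(G_k)_d=\sum_d\dim I_d^{(d-m)}=\dim B_m\le(m+1)^n.\tag{1}$$

### Step 2. Formal sections converge

We claim that $A_m=\hat A_m$. For $m=0$ this follows from (1). Let $m\ge1$ and $s\in\hat A_m$. Consider the linear map
$$\bigoplus_{i=0}^jH^0\big(X,H^{m(2j-i)}\big)\longrightarrow\hat A_{2emj},\qquad (a_i)\mapsto\sum_i a_is^{ei}.$$
The dimension of the source grows like $j^{n+1}$. That of the target is $O(j^n)$, by (1). For large $j$ we obtain a nontrivial relation
$$\sum_i a_is^{ei}=0.\tag{2}$$

At each $\gamma\in\Gamma$ we have $\mathcal J^{(k)}_\gamma\subset\mathfrak m_\gamma^k$, so $s$ has a formal Taylor series $s_\gamma$. By (2), this series is algebraic over the ring of convergent power series. That ring is algebraically closed in the ring of formal power series, so $s_\gamma$ converges.

Represent $s_\gamma$ by a holomorphic section on an open set $\Omega$ with $\Omega\cap\Gamma$ connected. This intersection is irreducible, because $\Gamma$ is normal. For every $k$, the sections $s_\gamma$ and $s$ of $\mathcal L^m/\mathcal J^{(k)}\mathcal L^m$ have the same germ at $\gamma$. Since the sheaves $\mathcal G_i$ are torsion-free, they agree on all of $\Omega\cap\Gamma$. Thus $s_\gamma$ has the Taylor series of $s$ at every point of $\Omega\cap\Gamma$. The germs $s_\gamma$ therefore glue to an element of $A_m$.

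### Step 3. Initial forms

Let $0\ne s\in A_m$. Let $k$ be its order along $\Gamma$, and let $d$ be its order at $v$. The $k$-th derivatives of $s$ define a nonzero section of $(\operatorname{Sym}^k\Omega^1_M\otimes\mathcal L^m)|_\Gamma$. Its pullback to $P$ vanishes to order at least $d-k$ along $E$.

This pullback lies in the subbundle $\operatorname{Sym}^kQ^*\otimes\mathcal L^m$, because it does so off $E$. On each fibre of $\pi$, that subbundle is a sum of copies of $\mathcal O(m)$. Hence $d-k\le m$.

In the coordinates of Lemma 3.3, the initial form of $s$ at $v$ therefore lies in
$$I_d^{(k)}\subset I_d^{(d-m)}.$$
After trivializing $\mathcal L$ at $v$, taking initial forms gives an injective homomorphism of bigraded algebras $\operatorname{gr}A\to B$. It is bijective by (1) and Step 2. This proves part 1.

### Step 4. The germs

Suppose that $B$ is finitely generated. Then so is $A$. Since $B$ has fraction field $\mathbb C(U)(t)$, the projective variety $Y=\operatorname{Proj}A$ has dimension $n$.

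The ring $A$ is normal. Indeed, a homogeneous element of its integral closure is a meromorphic section of a power of $\mathcal L$ that is locally integral over $\mathcal O_M$, and such a section is holomorphic.

Let $\Gamma_2\subset M$ be the compact complex space defined by $\mathcal J^{(2)}$. The bundle $\mathcal L$ is ample on $\Gamma_2$, and $A_m\to H^0(\Gamma_2,\mathcal L^m)$ is surjective by Steps 1 and 2. Taking $m$ large and divisible, we obtain a holomorphic map $M\to Y$ that embeds $\Gamma_2$.

We have $T_\gamma\Gamma_2=T_\gamma M$ at every $\gamma\in\Gamma$. So, after shrinking $M$, this map is an injective immersion. Since $Y$ is normal of dimension $n$, it is an open embedding.

The members of $\mathcal K$ through $x$ lift to the rulings of $\Gamma$. Their small deformations lift to smooth rational curves in $M$ of $\mathcal L$-degree one. This proves part 2.

### Step 5. Picard number one

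Now $H=L$. Let $s\in A_{em}$, viewed as a section of $\nu^*H^m$. Divide it by a nonzero rational section of $H^m$. This gives a meromorphic function $\phi$ on $M$, which is algebraic over $\mathbb C(X)$ by (2). We show that $\phi\in\mathbb C(X)$.

Let $q:X'\to X$ be the normalization of $X$ in $\mathbb C(X)(\phi)$. Local sections of $q_*\mathcal O_{X'}$ give meromorphic functions on $M$ that are integral over $\mathcal O_M$, hence holomorphic. So $\nu$ lifts to a holomorphic map $M\to X'$.

Let $\mathcal H\subset\operatorname{Hom}(\mathbb P^1,X)$ be the smooth irreducible variety of parametrized free members of $\mathcal K$. The evaluation map $\mathrm{ev}:\mathbb P^1\times\mathcal H\to X$ is smooth. Its general fibre is irreducible, because $\mathcal K_x$ is.

All maps in $\mathcal H$ close to a ruling lift to $M$, and hence to $X'$. The lifts to $X'$ of maps in $\mathcal H$ form a scheme of finite type, which therefore dominates $\mathcal H$. After replacing $\mathcal H$ by a dense Zariski open subset, we find a connected finite étale cover $\mathcal H'\to\mathcal H$ and a morphism $\mathbb P^1\times\mathcal H'\to X'$ over $X$.

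The fibre product $F=X'\times_X(\mathbb P^1\times\mathcal H)$ is smooth over $X'$ with irreducible general fibre. So $F$ is normal and irreducible. The composition
$$\mathbb P^1\times\mathcal H'\longrightarrow F\longrightarrow\mathbb P^1\times\mathcal H$$
is finite étale. Thus $F$ is an intermediate normal cover of an étale cover, and so it is étale over $\mathbb P^1\times\mathcal H$. By smooth descent, $q$ is étale over the open set $X^\circ=\mathrm{ev}(\mathbb P^1\times\mathcal H)$.

The set $X^\circ$ contains complete curves, and every prime divisor of $X$ is ample. So $X\setminus X^\circ$ has codimension at least two. Fano manifolds are simply connected, hence $X^\circ$ is simply connected. It follows that $q$ has degree one.

Thus $s$ is the pullback of a rational section of $H^m$. Every prime divisor of $X$ meets $\nu(\Gamma)$, and $\nu$ is a local biholomorphism. So this rational section has no poles, and
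$$A_{em}=H^0(X,H^m).$$

By (1) there is a nonzero $s\in A_1$. Then $s^e\in H^0(X,H)$. Every component of the divisor of $s^e$ meets $\nu(\Gamma)$, so its multiplicity is divisible by $e$. Since $H$ generates $\operatorname{Pic}X$, we get $e=1$ and $A=R(X)$. This proves part 3. ∎

## 5. Proof of Theorem 1.3

Put $R=R(S)$. It is Cohen–Macaulay of dimension $r+1$, and $R=B(W)$ by Lemma 2.3. For $S=\mathbb P^r$ this just says $R=\mathbb C[V][t]$, with $G_k(W)=0$ for $k>0$.

**Lemma 5.1.** *Every nonzero $G_k(W)$ has depth at least $\delta+1$.*

*Proof.* This is clear for $\mathbb P^r$. In the other cases, consider the parabolic group that preserves the open cell $V\subset S$. It acts on $V$ by affine maps. Its orbit closures in $S$ form a chain
$$S\supset D\supset D_2\supset\cdots,$$
where $D=\{t=0\}$ [RRS].

For $LG(l,2l)$, $Gr(a,a+b)$ and $\mathbb S_l$, the open cell consists of the subspaces transverse to a fixed subspace. The variety $D_2$ consists of those meeting the fixed subspace in dimension at least $2$, $2$ and $4$ respectively. Its codimension is $3$, $4$ and $6$. For $E_6/P_1$, it is an 8-dimensional quadric. For $E_7/P_7$, it is the 17-dimensional cone over $E_6/P_1$. In every case, $\operatorname{codim}D_2=\delta+2$.

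Let $u_1,\dots,u_r$ be linear coordinates on $V$. The common zero set of $t,u_1,\dots,u_r\in R_1$ is invariant under the parabolic group. It does not contain $D$, since $u_i\notin tR$. So it lies in $D_2$.

The ideal $(u_1,\dots,u_r)$ therefore has height at least $\delta+1$ in the Cohen–Macaulay ring $R/tR=\bigoplus_kG_k(W)$. The local cohomology of this ring with support in $(u_1,\dots,u_r)$ vanishes in degrees at most $\delta$. The same holds for each direct summand $G_k(W)$. ∎

Write $R[y]=R[y_i:d_i\ge2]$, where $y_i$ has degree $d_i-1$ and weight $d_i$. Put $g_i=f_i$ if $d_i=1$, and $g_i=f_i-ty_i$ otherwise.

**Lemma 5.2.** *The variety $Z\subset\mathbb PU$ is irreducible, nondegenerate and of positive dimension, and it satisfies $(*)$. The sequence $g_1,\dots,g_c$ is regular, and*
$$B(Z)\cong R[y]/(g_1,\dots,g_c).$$

*Proof.* We have $\dim Z\ge1$, because $\dim W\ge\delta$.

First, $f_1,\dots,f_c$ is a regular sequence on each nonzero $G_k(W)$. Suppose this is known for $f_1,\dots,f_i$, with $i<c$. The quotient by these forms has positive depth, by Lemma 5.1. Its associated sheaf is a vector bundle on the Cohen–Macaulay scheme $W\cap\{f_1=\dots=f_i=0\}$. The form $f_{i+1}$ vanishes on no component of this scheme, so it is a nonzerodivisor on the quotient. Consequently
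$$\operatorname{depth}\,G_k(W)/(f)G_k(W)\ge\delta+1-c\ge2.\tag{3}$$

Restriction of polynomials to $U$, together with $y_i\mapsto f_it^{-1}$, defines a bigraded homomorphism
$$\psi:R[y]/(g)\to B(Z).$$
Modulo $t$ it becomes
$$\Big(\bigoplus_kG_k(W)/(f)G_k(W)\Big)[y]\longrightarrow\bigoplus_kG_k(Z).\tag{4}$$

Grade both sides of (4) by $k$, giving each $y_i$ the value $k=1$. The $k$-th pieces are finitely generated graded $\mathbb C[U]$-modules. On their associated sheaves, (4) is the $k$-th symmetric power of the map
$$N_W^*|_Z\oplus\bigoplus_{d_i\ge2}\mathcal O_Z(-d_i)\longrightarrow N^*_{Z/\mathbb PU}.$$
This map is an isomorphism, because the intersection defining $Z$ is transverse.

By (3), the $k$-th piece of the source of (4) is therefore all of $H^0_*(\operatorname{Sym}^kN_Z^*)$. The module $G_k(Z)$ embeds in this same module. Hence (4) is an isomorphism, and $\operatorname{depth}G_k(Z)\ge2$. This gives $(*)$.

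For $k=0$ we get $H^0(\mathcal O_Z)=\mathbb C$ and $H^0(\mathcal O_Z(1))=U^*$. So $Z$ is connected and nondegenerate.

By the graded Nakayama lemma, $\psi$ is surjective. Since $t$ is a nonzerodivisor in $B(Z)$, the kernel $K$ of $\psi$ satisfies $K=tK$, so $K=0$. Finally,
$$\dim R[y]-c=\dim U+1=\dim B(Z).$$
As $R[y]$ is Cohen–Macaulay, the sequence $g_1,\dots,g_c$ is regular. ∎

**Lemma 5.3.** *If $S\ne\mathbb P^r$, then $H^i_*(S,T_S)=0$ for $1\le i\le\delta$.*

*Proof.* Let $\alpha$ be the simple root defining $S$, and let $\varpi$ be the corresponding fundamental weight. Let $\theta$ be the highest root and $\rho$ the half-sum of the positive roots. By Bott's theorem, $T_S(-j)$ has no cohomology if $\lambda_j=\theta+\rho-j\varpi$ is singular. Otherwise its cohomology lies in a single degree, namely the number of positive coroots on which $\lambda_j$ is negative. For $j\le0$ this degree is zero.

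For $LG(l,2l)$ we have $\lambda_j=(l+2-j,\,l-1-j,\dots,1-j)$. For $1\le j<l$ it has a zero entry, and for $j\ge l$ it has at least two negative entries. So $H^1_*(T_S)=0$.

The other cases are simply laced. Let $h$ be the Coxeter number. There are $r$ positive roots $\beta$ involving $\alpha$, and for them
$$\langle\lambda_j,\beta^\vee\rangle=w(\beta)-j,\qquad w(\beta)=\operatorname{ht}\beta+\langle\theta,\beta^\vee\rangle.$$
Among these roots, those orthogonal to $\theta$ attain every height from $1$ to $h_0$. Those with $\langle\theta,\beta^\vee\rangle=1$ attain every height from $h_1$ to $h-2$. The values are:

| | $Gr(a,a+b)$ | $\mathbb S_l$ | $E_6/P_1$ | $E_7/P_7$ |
|---|---|---|---|---|
| $h_0$ | $a+b-3$ | $2l-7$ | 5 | 9 |
| $h_1$ | $a$ | $l-2$ | 4 | 6 |

In every case $h_1\le h_0$. So the values $w(\beta)$ for $\beta\ne\theta$ are exactly $1,\dots,h-1$. Thus $\lambda_j$ is singular for $1\le j\le h-1$. For $j\ge h$, any cohomology lies in degree at least $r-1>\delta$. ∎

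Write $T^i(R,-)$ for André–Quillen cohomology over ℂ, and put $B=B(Z)$.

**Lemma 5.4.** *$T^1(R,B)=0$.*

*Proof.* For $S=\mathbb P^r$, the ring $R$ is a polynomial ring and there is nothing to prove. Otherwise let $C^\circ=\operatorname{Spec}R\setminus\{0\}$, which is smooth.

Since $R$ has depth $r+1$, the complex $R\mathrm{Hom}(\mathbb L_R,R)$ has no local cohomology at the vertex in degrees at most $r$. Here $\mathbb L_R$ is the cotangent complex. This gives the usual isomorphisms (see [Sch] for $i=1$)
$$T^i(R,R)\cong H^i(C^\circ,T_{C^\circ}),\qquad 1\le i\le r-1.$$
The bundle $T_{C^\circ}$ is an extension of the pullback of $T_S$ by $\mathcal O_{C^\circ}$. By Lemma 5.3, $T^i(R,R)=0$ for $1\le i\le\delta$. The same holds for $T^i(R,R[y])$, since $R[y]$ is a free $R$-module.

The long exact sequences for the regular sequence $g_1,\dots,g_c$ now give, by induction on $j$,
$$T^i\big(R,R[y]/(g_1,\dots,g_j)\big)=0\qquad\text{for }1\le i\le\delta-j.$$
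Take $j=c\le\delta-1$. ∎

*Proof of Theorem 1.3.* By Lemma 5.2, Theorem 1.5 applies and $B$ is finitely generated. It remains to find a presentation of the algebra $A$ of that theorem.

Let $A_m^{\ge d}$, for $d\in\mathbb Z$, denote its filtration. Form the Rees algebra
$$\mathcal A=\bigoplus_{m,d}A_m^{\ge d}\,\varepsilon^{-d}\subset A[\varepsilon,\varepsilon^{-1}].$$
It is a bigraded, torsion-free $\mathbb C[\varepsilon]$-algebra, in which $\varepsilon$ has degree $0$ and weight $-1$. We have $\mathcal A/(\varepsilon)=B$ and $\mathcal A/(\varepsilon-1)=A$.

In any fixed bidegree, $\varepsilon^j\mathcal A$ vanishes for large $j$. The same holds for $\varepsilon^jR[y][\varepsilon]$. So Nakayama's lemma for $\varepsilon$ applies to bigraded submodules and quotients of these two algebras.

The obstruction to lifting a homomorphism $R\to\mathcal A/(\varepsilon^j)$ to $\mathcal A/(\varepsilon^{j+1})$ lies in $T^1(R,B)=0$. The lift of a bigraded homomorphism can be chosen bigraded, because $R$ has a bihomogeneous presentation. Starting from $R\to B$, the successive lifts stabilize in each bidegree and give a homomorphism $R\to\mathcal A$. Lifting the $y_i$ as well, we obtain a bigraded homomorphism
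$$R[y][\varepsilon]\to\mathcal A.$$

By Nakayama's lemma it is surjective. Since $\mathcal A$ has no $\varepsilon$-torsion, its kernel $K$ satisfies $K/\varepsilon K=(g_1,\dots,g_c)$. By Nakayama's lemma again, $K$ is generated by bihomogeneous lifts of the $g_i$.

Setting $\varepsilon=1$ gives $A=R[y]/(F_1,\dots,F_c)$ with $\deg F_i=d_i$. The sequence is regular, because $\dim A=\dim B$. ∎

## 6. Applications

### 6.1. Proof of Theorem 1.1

Take $S=\mathbb P^n$ and $V=U$. The condition $c<\delta=n-1$ means that $\dim Z\ge1$. Theorems 1.3 and 1.5 give the main assertion, and (a) is a special case of it.

We use two observations. First, $\operatorname{Spec}R(X)\setminus\{0\}$ is the $\mathbb C^*$-bundle of $L^{-1}$. It is smooth, and $\mathbb C^*$ acts freely on it. Second, if a relation has a nonzero linear term, we can eliminate that relation together with a generator of the same degree. Repeating this gives a *minimal presentation*, in which no relation has a linear term.

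(b) In a minimal presentation, the generators of degree greater than one have distinct degrees, forming a set $\Lambda\subset\{2,\dots,d-1\}$. There is one relation of each degree in $\Lambda\cup\{d\}$.

Suppose that $\Lambda\ne\emptyset$, and let $y$ be the generator of degree $k=\max\Lambda$. No relation contains a pure power of $y$. For the relations of degree at most $k$ this follows from minimality. For the last relation it holds because $k\nmid d$. So the $y$-axis lies in $\operatorname{Spec}R(X)$. Its nonzero points have stabilizer of order $k>1$, a contradiction. Hence $\Lambda=\emptyset$, and $X$ is a hypersurface of degree $d$.

(c) If $c=1$ and $d_1\ge3$, then $d_1-1\nmid d_1$, and the $y_1$-axis gives the same contradiction. So $d_1=2$.

If the structure is locally flat, Lemmas 2.3 and 5.2 give
$$R(X)=\mathbb C[t,u_1,\dots,u_n,y_1,\dots,y_c]/(f_i(u)-ty_i).$$
At a point with $t=u=0$ and $y\ne0$, the Jacobian matrix of the relations has rank one. Smoothness forces $c=1$. ∎

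### 6.2. Proof of Theorem 1.2

We may assume that $X$ spans $\mathbb P^N$ and is not a linear space. Then $n\ge2$, and the variety of lines $Z$ is a proper subvariety of $\mathbb PT_xX$. Being irreducible and nondegenerate, it has positive dimension.

The covering family of lines is proper. Consider the quotient of $X$ by chains of these lines [Ko, IV.4.16]. The tangent space at $x$ of its fibre contains $\hat Z$, which spans $T_xX$. So the quotient is a point, and $X$ has Picard number one [Ko, IV.3.13.3]. Since $X$ contains lines, $L=\mathcal O_X(1)$.

By Theorem 1.1, there is a minimal presentation
$$R(X)=\mathbb C[w_0,\dots,w_{n+k}]/(F_1,\dots,F_k),\qquad k\le\operatorname{codim}Z<n.$$
The generators of degree one form a basis of $H^0(X,L)$. So we may take $w_0,\dots,w_N$ to be the coordinates of $\mathbb P^N$. These functions map $\operatorname{Spec}R(X)\setminus\{0\}$ isomorphically onto the punctured affine cone over $X$.

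Suppose that $n+k>N$, and put $w=w_{n+k}$. The $k$ polynomials $\partial F_j/\partial w$ vanish at the origin, by minimality. Since $\dim R(X)=n+1>k$, they have a common zero $\xi\ne0$ on $\operatorname{Spec}R(X)$. Then $\partial/\partial w$ is a nonzero tangent vector at $\xi$ that is killed by $dw_0,\dots,dw_N$. This is a contradiction.

Hence $N=n+k$, and $F_1,\dots,F_k$ generate the homogeneous ideal of $X\subset\mathbb P^N$. ∎

### 6.3. Proof of Corollary 1.4

**Part 1.** The three varieties $Z$ are the smooth hyperplane sections of $\mathbb P^{l-1}\times\mathbb P^{l-1}$, $Gr(2,2l)$ and $E_6/P_1$. Each is unique up to projective equivalence. Theorem 1.3 with $c=d_1=1$ gives $A=R(S)/(F_1)$ with $F_1$ linear.

Conversely, a smooth hyperplane section of $S$ has Picard number one. Its scheme of lines through a general point is smooth and is a hyperplane section of $W$.

**Part 2.** The six varieties and their VMRTs are listed in [Liu, Table 3].

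*The three hyperplane sections.* For $Gr(3,6)$, $\mathbb S_6$ and $E_7/P_7$, the hyperplanes giving smooth sections form a single orbit [LM]. So these cases follow from part 1.

*The double Cayley Grassmannian.* Here $Z\subset\mathbb P\mathfrak g_2$ is the adjoint variety. By [HL24] (see also [Liu, Corollary D]), a VMRT-structure of this type is either locally flat or locally equivalent to that of the double Cayley Grassmannian. In the second case, the extension theorem of [HM01] gives an isomorphism with that variety.

It remains to exclude the flat case, in which $X=\operatorname{Proj}B(Z)$ by Lemma 2.3. We use a torus-fixed surface, as in [CFL]. Let $\mathfrak t\subset\mathfrak g_2$ be a Cartan subalgebra. Its closure in $X$ is a component of the fixed locus of a maximal torus of $G_2$, so it is smooth. We compute this closure.

Embed $\mathfrak g_2\subset\mathfrak{so}_7=\wedge^2\mathbb C^7$. Then $\mathfrak t=\{a_1+a_2+a_3=0\}$, acting with eigenvalues $0,\pm a_i$. Every $z\in\hat Z$ satisfies $z\wedge z=0$. By Lemma 2.1(a), the components of all exterior powers of $u\in\mathfrak g_2$ lie in $B_1$. Their restrictions to $\mathfrak t$ span the functions
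$$1,\quad a_i,\quad a_ia_j\ (i\ne j),\quad a_1a_2a_3.$$

These functions embed the closure $\Sigma$ of $\mathfrak t$ in $(\mathbb P^1)^3$. The surface $\Sigma$ is normal. At $(\infty,\infty,\infty)$ it has the singularity
$$b_1b_2+b_2b_3+b_3b_1=0,\qquad b_i=1/a_i.$$
Its boundary consists of the three curves $C_k=\{a_i=a_j=\infty\}$, where $\{i,j,k\}=\{1,2,3\}$. The section $1$ of $\mathcal O_\Sigma(1)$ has divisor $2(C_1+C_2+C_3)$.

The lines $a_k=\text{const}$ meet $C_k$ transversally. Their direction is the coroot of a long root. It is a sum of two nilpotent elements of the corresponding $\mathfrak{sl}_2$, hence of two elements of $\hat Z$. By Lemma 2.1(a), every element of $B_m$ has degree at most $2m$ on these lines. It therefore restricts to a section of $\mathcal O_\Sigma(m)$.

The restriction of $B(Z)$ to $\mathfrak t$ thus lies between the homogeneous coordinate ring of $\Sigma$ and its section ring. So the closure of $\mathfrak t$ in $X$ is the singular surface $\Sigma$, a contradiction.

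*The two remaining varieties.* The hyperplane section of $LG(3,6)$ has VMRT $v_4(\mathbb P^1)$ and $h^0(L)=13$. A general linear section of $Gr(2,6)$ of codimension three has Picard number one and $h^0(L)=12$. Its VMRT is a general curve section of $\mathbb P^1\times\mathbb P^3$, which is also $v_4(\mathbb P^1)$.

The Cayley Grassmannian has VMRT $\mathbb P^1\times v_3(\mathbb P^1)$ and $h^0(L)=28$ [Ma]. A general linear section of $Gr(2,8)$ of codimension four has Picard number one and $h^0(L)=24$. Its VMRT is a general section of $\mathbb P^1\times\mathbb P^5$ of codimension four. A general map $\mathcal O^6\to\mathcal O(1)^4$ on $\mathbb P^1$ has kernel $\mathcal O(-2)^2$. So this section is the rational normal scroll of type $(3,3)$, which is $\mathbb P^1\times v_3(\mathbb P^1)$.

Neither of these two symmetric varieties is therefore determined by its VMRT. ∎

The first of these two examples also shows that the bound $c<\delta$ in Theorem 1.3 cannot in general be replaced by $c\le\delta$.
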